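\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,enumerate}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pair}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\dbar}{\overline\partial}
\def\1{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}

\title[Ergodicity of volume on K3 surfaces]{Ergodicity of Volume for Meromorphic Maps on K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F80, 37A25, 37D25, 32H50, 14J28}
\keywords{meromorphic maps, K3 surfaces, ergodicity, unstable manifolds, positive currents}

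\begin{document}

\begin{abstract}
A dominant meromorphic self-map of a K3 surface preserves the canonical volume. We prove that if the map is not invertible, then the volume is exact, hence ergodic and mixing of all orders, unless the two dynamical degrees are equal and the map preserves a genus one fibration. This covers every non-invertible map of small topological degree. For an automorphism, the same method shows that the points with a positive Lyapunov exponent form at most one ergodic component, which is Bernoulli. We also construct maps that do not come from tori and for which the volume is both exact and hyperbolic of saddle type.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a complex K3 surface, not necessarily projective, and let $\Omega$ be a holomorphic $2$-form on $X$, scaled so that $\nu=\Omega\wedge\overline\Omega$ is a probability measure. Every dominant meromorphic map $f:X\dashrightarrow X$ multiplies $\Omega$ by a constant, and therefore leaves $\nu$ invariant. This paper asks whether the orbit of a point chosen at random according to $\nu$ is equidistributed in $X$.

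What is known depends on the topological degree $\lambda_2$ of $f$ and on its first dynamical degree $\lambda_1$, which is the growth rate of $(f^n)^*$ on $H^{1,1}(X)$. If $\lambda_2>\lambda_1$, then $\nu$ is the equilibrium measure of $f$, and it is mixing by the work of Guedj \cite{G} and of Dinh and Sibony \cite{DS}. If $\lambda_2=1<\lambda_1$, then $f$ is an automorphism of positive entropy. The volume is ergodic for \emph{Kummer examples}, that is, for maps bimeromorphically conjugate to a finite quotient of an affine map of a torus. It is not ergodic for McMullen's automorphisms with Siegel disks \cite{Mc}. Whether it can be ergodic, or have a positive Lyapunov exponent, for any other automorphism is a well-known open problem. The positive results of Cantat and Dujardin \cite{CD} concern large groups of automorphisms and their random products, not a single map.

Between these two classes lie the non-invertible maps of \emph{small topological degree}, those with $2\le\lambda_2<\lambda_1$. Diller, Dujardin and Guedj constructed their invariant currents \cite{DDG1} and a mixing measure of maximal entropy \cite{DDG3}; see \cite{DR,LZ} for recent work on that measure. In \cite[\S4]{DDG1} they gave examples on K3 surfaces, and used the invariance of $\nu$ to show that the Fatou set is empty. The measure of maximal entropy need not describe $\nu$-typical orbits, however. For automorphisms, it is absolutely continuous only in the Kummer case \cite{CDp,FT}. To our knowledge, ergodicity of $\nu$ has not been established for any map with $\lambda_2<\lambda_1$ other than a Kummer example.

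\medskip
\begin{center}$\diamond$\end{center}
\medskip

Our main theorem settles the question for all non-invertible maps of small topological degree. Recall that $\nu$ is \emph{exact} if every measurable set which is, for each $n$, the preimage of a set under $f^n$ has measure $0$ or $1$.

\begin{theo}\label{main}
Let $f$ be a dominant meromorphic self-map of a K3 surface with $\lambda_2\ge2$. Then $\nu$ is exact, unless $\lambda_1=\lambda_2$ and $f$ preserves a genus one fibration.
\end{theo}

The exception is needed, since multiplication by an integer along an elliptic fibration preserves each fiber. Exactness implies mixing of all orders \cite{Ro}. In particular, almost every orbit is equidistributed. It also implies that
$$
\frac1{\lambda_2^n}\sum_{f^n(y)=x}u(y)\longrightarrow\int u\,d\nu\quad\text{in }L^1(\nu),\qquad\text{for every }u\in L^1(\nu).
$$
So preimages of points equidistribute in measure even when the topological degree is small. A covering argument extends the theorem to other surfaces.

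\begin{coro}\label{other}
Let $g$ be a meromorphic self-map of a compact K\"ahler surface $Y$, with $2\le\lambda_2<\lambda_1$. Let $\eta\ne0$ be a meromorphic section of $K_Y^{\otimes m}$ such that $g^*\eta$ is a constant multiple of $\eta$ and the measure $|\eta|^{2/m}$ has mass one. Then this measure is exact. Such a section exists whenever $Y$ is not rational.
\end{coro}

Let $\chi^+\ge\chi^-$ be the Lyapunov exponents of $f$, which are defined $\nu$-almost everywhere, and put $P=\{\chi^+>0\}$. The set $P$ has full measure when $\lambda_2\ge 2$. For automorphisms we do not know that it has positive measure, so we do not solve the open problem mentioned above. We do show that positivity of the exponent almost everywhere would imply ergodicity.

\begin{theo}\label{auto}
Let $f$ be an automorphism of a K3 surface with $\lambda_1>1$. If $\nu(P)>0$, then the restriction of $\nu$ to $P$ is ergodic and Bernoulli.
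\end{theo}

In Section \ref{sec:examples} we show that Theorem \ref{main} is not only about expanding maps.

\begin{theo}\label{examples}
On the Kummer surface of the square of any elliptic curve, there are maps with $\lambda_2=9<\lambda_1$ which are not Kummer examples, and for which $\nu$ is exact with $\chi^+>0>\chi^-$.
\end{theo}

Hopf's argument for ergodicity normally links two points through stable and unstable manifolds (see \cite{Pe,HHTU}). In Theorem \ref{main} we have no control on the sign of $\chi^-$, so there may be no stable manifolds. We use instead that the unstable manifolds of a non-invertible map can cross one another. In \cite{DDG1} this possibility is the reason why the forward invariant current is woven and not necessarily laminar. We show that cohomology forces such crossings to occur for the volume. Let $\alpha^+$ and $\alpha^-$ be the leading eigenclasses of $f^*$ and $f_*$. The proof runs as follows.

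\begin{enumerate}
\item[-] If $\alpha^+$ or $\alpha^-$ has zero self-intersection, then $f$ is a Kummer example or preserves a fibration. This rests on a rigidity theorem from \cite{DDG1} (Section \ref{sec:K3}).
\item[-] Almost all of $X$ is covered by absolutely continuous families of unstable disks. The far images of a set violating exactness are almost saturated by these disks (Section \ref{sec:disks}).
\item[-] Averaging such a family gives a positive current which is not closed. Because $\nu$ is invariant, its images under $f^n$ are close enough to being closed that their wedge products are computed by cohomology. For two families the product is a positive multiple of $\lambda_1^{2n}(\alpha^-)^2$, up to a smaller error (Section \ref{sec:wedge}).
\item[-] Hence any two families eventually cross on a set of positive volume, and this gives exactness (Section \ref{sec:ergodic}).
\end{enumerate}

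Several ingredients come from elsewhere. Holomorphic motions were used to study holonomy in \cite{BLS}. Wedge products of non-closed currents were computed by Hodge theory in \cite{FS}. The covering argument in Section \ref{sec:K3} follows an idea of \cite{NZ}. The estimate of $\chi^-$ in Section \ref{sec:examples} adapts the method of Andersson, Carrasco and Saghin \cite{ACS} for endomorphisms of the real torus.

\section{Meromorphic maps on K3 surfaces}\label{sec:K3}

\subsection{Volume and cohomology}

Fix a K\"ahler form $\omega$ on $X$. The form $f^*\Omega$ extends holomorphically across the finite indeterminacy set $I$. So $f^*\Omega=t\Omega$, and integration gives $|t|^2=\lambda_2$. It follows that $f$ is a local biholomorphism on $X\setminus I$, and that it is an unramified covering of degree $\lambda_2$ over the complement of the curve $B=f(I)$. It also follows that $f_*\nu=\nu$. For each $n$, the set $I_n$ of points $y$ with $f^j(y)\in I$ for some $0\le j<n$ is finite. Since $f$ contracts no curve, $(f^n)^*=(f^*)^n$ on cohomology. When $\lambda_2=1$, the map is an automorphism.

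We write $\alpha\cdot\beta$ for the intersection product, for which $f^*$ and $f_*$ are adjoint. We will use the following results.

\begin{thm}[{\cite[Theorem 5.1]{DF}, \cite[\S1.3 and \S5]{DDG1}}]\label{known}
Suppose that $\lambda_1^2>\lambda_2$.
\begin{enumerate}[(i)]
\item The number $\lambda_1$ is a simple eigenvalue of $f^*$ and of $f_*$ on $H^{1,1}_\R(X)$, and the other eigenvalues have modulus at most $\sqrt{\lambda_2}$. There are nef classes $\alpha^\pm$ with $f^*\alpha^+=\lambda_1\alpha^+$, $f_*\alpha^-=\lambda_1\alpha^-$ and $\alpha^+\cdot\alpha^-=1$.
\item If $\lambda_2<\lambda_1$ and one of $(\alpha^+)^2$, $(\alpha^-)^2$ vanishes, then there is a modification $X\to\check X$ onto a normal surface on which $f$ induces a holomorphic map contracting no curve.
\end{enumerate}
\end{thm}

Equalities between measurable sets are understood up to $\nu$-null sets. A \emph{tail set} is a set $A$ such that $A=f^{-n}(A_n)$ for some measurable sets $A_n$, $n\ge0$. Then $\nu(A_n)=\nu(A)$ and $f^{-1}(A_{n+1})=A_n$. Exactness means that every tail set has measure $0$ or $1$. It passes to factors.

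\subsection{When an eigenclass has zero self-intersection}

\begin{lem}\label{torus}
An affine self-map of a two-dimensional complex torus with $2\le\lambda_2<\lambda_1$ is exact for the Haar measure.
\end{lem}

\begin{proof}
Let $\Lambda$ be the lattice, and let $a,b$ be the eigenvalues of the linear part $M$, with $|a|\ge|b|$. Then $\lambda_1=|a|^2$ and $\lambda_2=|ab|^2$, so $|b|<1<|a|$. The $L^2$ functions measurable with respect to the tail sets are spanned by the characters in $L=\bigcap_n(M^{t})^n\Lambda^\vee$, and $M^t$ restricts to an automorphism of $L$.

If $L\ne0$, the characteristic polynomial of $M$ on $\Lambda$ has a monic irreducible factor $Q$ over $\Z$ with $Q(0)=\pm1$. The kernel of $Q(M)$ is then a nonzero complex subspace on which $M$ has real determinant $\pm1$. But this determinant is one of $|a|^2$, $|b|^2$, $|ab|^2$, and none of these equals $1$.
\end{proof}

\begin{prop}\label{isotropic}
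Suppose that $2\le\lambda_2\le\lambda_1$ and that one of $(\alpha^+)^2$, $(\alpha^-)^2$ vanishes. If $\lambda_2=\lambda_1$, then $f$ preserves a genus one fibration. If $\lambda_2<\lambda_1$, then $f$ is a Kummer example and $\nu$ is exact.
\end{prop}

\begin{proof}
Suppose that $\lambda_2=\lambda_1$. The eigenvalues on $H^{2,0}\oplus H^{0,2}$ have modulus $\sqrt{\lambda_2}$. So the integer $\lambda_1$ is a simple eigenvalue of $f^*$ and $f_*$ on $H^2(X,\Z)$, and $\alpha^\pm$ are proportional to integral classes. On a K3 surface, a nonzero integral nef class of square zero is a multiple of the class of a fiber $\Gamma$ of a genus one fibration \cite[Chapters 2 and 17]{Hu}. Whichever of $\alpha^\pm$ it comes from, we get $f_*\Gamma\cdot\Gamma=\Gamma\cdot f^*\Gamma=0$. Hence $f$ maps fibers to fibers.

Suppose that $\lambda_2<\lambda_1$, and let $\check f$ be the finite self-map of $\check X$ given by Theorem \ref{known}(ii). The contracted curves have negative square, so they are $(-2)$-curves, and $\check X$ has only Du Val singularities. Let $G_y$ be the finite local fundamental group at $y\in\check X$. The map $\check f$ is unramified in codimension one, because it multiplies $\Omega$ by a constant. So it induces an endomorphism $f_\sharp$ of the finitely generated group $\pi=\pi_1(\check X_{\rm reg})$. For every $y$,
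$$
\sum_{\check f^n(x)=y}|G_y|/|G_x|=\lambda_2^n.
$$
There are finitely many singular points. For some large $n$, each of them therefore has a smooth preimage under $\check f^n$. Every $G_y$ then injects into $\pi/N_0$, where $N_0$ is the kernel of the monodromy of $\check f^n$.

Put $N=\bigcap_{k\ge0}f_\sharp^{-k}(N_0)$. This is a normal subgroup of finite index, since $\pi$ has only finitely many subgroups of index at most $[\pi:N_0]$. It satisfies $f_\sharp(N)\subset N$. The corresponding Galois cover $A\to\check X$ is smooth, and $\check f$ lifts to an unramified self-map of $A$ of degree $\lambda_2\ge2$. Thus $A$ is a K\"ahler surface with trivial canonical bundle and Euler characteristic zero, that is, a torus. The lift has the same dynamical degrees as $f$, and Lemma \ref{torus} shows that $\nu$ is exact.
\end{proof}

\section{Families of unstable disks}\label{sec:disks}

\subsection{Inverse branches and Lyapunov exponents}

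Choose a subanalytic triangulation of $X$ in which $B$ is a subcomplex, and let $Z$ be its $3$-skeleton. (If $\lambda_2=1$, take $Z=\emptyset$ and disregard the estimates involving $Z$.) Over each open $4$-simplex, $f$ has $\lambda_2$ holomorphic inverse branches. Numbering them, we get holomorphic maps $g_1,\dots,g_{\lambda_2}:X\setminus Z\to X$. An \emph{itinerary} is a sequence $\tau\in\{1,\dots,\lambda_2\}^{\N}$, and we write
$$
g_\tau^n=g_{\tau_n}\circ\dots\circ g_{\tau_1}.
$$
Let $\hat\nu$ be the product of $\nu$ with the uniform Bernoulli measure on itineraries. Since $g_i^*\nu=\nu/\lambda_2$, the map
$$
\sigma(x,\tau)=\bigl(g_{\tau_1}(x),(\tau_2,\tau_3,\dots)\bigr)
$$
preserves $\hat\nu$ and is invertible almost everywhere. Its inverse is the natural extension of $f$.

By the {\L}ojasiewicz inequality, $\norm{(Dg_i(x))^{\pm1}}\le C\dist(x,Z)^{-\kappa}$ for some $C,\kappa>0$. Moreover $\log\dist(\cdot,Z)$ is $\nu$-integrable. So the two-sided Oseledets theorem applies to the cocycle $Dg_\tau^n$. Its exponents are $-\chi^+$ and $-\chi^-$, where $\chi^\pm$ are the exponents of $f$, and
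$$
\chi^++\chi^-=\tfrac12\log\lambda_2 .
$$
In particular $P=\{\chi^+>0\}$ has full measure when $\lambda_2\ge2$.

The same two estimates are the hypotheses of Pesin's unstable manifold theorem for maps with singularities (see \cite{Ru,KS}, and \cite{DT} for meromorphic maps). We use it in the following form, where $\D$ is the unit disk.

\begin{thm}\label{pesin}
For almost every $\tau$, the set $P$ is covered, up to a null set, by countably many sets which in suitable holomorphic coordinates have the form
$$
\{(z,H(z,a)):z\in\D,\ a\in E_0\}.
$$
Here $E_0\subset\C$ is compact, and $H$ is continuous, holomorphic in $z$, injective in $a$, and satisfies $H(0,a)=a$. The maps $g_\tau^n$ are defined on each graph $W_a$ of $H(\cdot,a)$, and $\diam g_\tau^n(W_a)\le Ce^{-\gamma n}$ for constants $C,\gamma>0$ independent of $a$ and $n$.
\end{thm}

Where $\chi^+>\chi^-$, the graphs are the local strong unstable manifolds through the points of a compact Pesin block. It matters that $\tau$ is fixed. These graphs are then local stable manifolds of a single sequence of maps $g_\tau^n$, so two of them that meet coincide. Where $\chi^+=\chi^->0$, the local unstable manifold is a ball, and we cut a bidisk inside it into horizontal disks.

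We call $\tau$ \emph{regular} if the conclusion of Theorem \ref{pesin} holds and $(x,\tau)$ is Oseledets regular for almost every $x$. Almost every itinerary is regular.

\subsection{Boxes}

We write $\Leb$ for Lebesgue measure on $\C^2$, and $|F|$ for the area of $F\subset\C$.

\begin{defn}
Let $\tau$ be regular. A \emph{box} with itinerary $\tau$ is a continuous injective map $\varphi:\D\times E\to X$, with $E\subset\C$ compact and $|E|>0$, such that for some $C,\gamma>0$:
\begin{enumerate}[(i)]
\item each $\varphi_a=\varphi(\cdot,a)$ is a holomorphic embedding;
\item each $g_\tau^n\circ\varphi_a$ is defined on $\D$, and its image has diameter at most $Ce^{-\gamma n}$;
\item $C^{-1}\nu\le\varphi_*\Leb\le C\nu$ on the image of $\varphi$.
\end{enumerate}
\end{defn}

In complex dimension two, the absolute continuity in (iii) needs no distortion estimate.

\begin{lem}\label{cover}
If $\tau$ is regular, then $P$ is covered, up to a null set, by the images of countably many boxes with itinerary $\tau$.
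\end{lem}

\begin{proof}
A map $H$ as in Theorem \ref{pesin} is a holomorphic motion of $E_0$. By S{\l}odkowski's theorem \cite{Sl}, it extends to a holomorphic motion of $\C$. Each $H(z,\cdot)$ is then quasiconformal, with dilatation at most $(1+|z|)/(1-|z|)$. Such a map preserves null sets and satisfies the change of variables formula, with a Jacobian $J(z,a)$ that is positive almost everywhere \cite[Chapters 3 and 12]{AIM}.

Fix a disk $\Delta\supset E_0$. The Dirichlet integral of a quasiconformal map is controlled by its dilatation and the area of its image. So $H(z,\cdot)$ is bounded in $W^{1,2}(\Delta)$, locally uniformly in $z$. By Cauchy's formula, the coefficients of the expansion $H(z,a)=\sum z^kH_k(a)$ satisfy $\norm{H_k}_{W^{1,2}(\Delta)}\le C_rr^{-k}$ for every $r<1$. Hence, for almost every $a$, the series $\sum z^k\partial H_k(a)$ and $\sum z^k\dbar H_k(a)$ converge on $\D$. This gives a version of $J$ that is continuous in $z$ for almost every $a$.

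It follows that $\D\times E_0$ is covered, up to a null set, by countably many products $D\times E$ on which $J$ lies between two positive constants. Here $D\Subset\D$ is a disk and $E$ is compact with $|E|>0$. After rescaling $D$, the restriction of $(z,a)\mapsto(z,H(z,a))$ to each product is a box. By Fubini's theorem, the omitted null set has null image.
\end{proof}

\begin{lem}\label{expand}
If $\varphi$ is a box, then $|(f^n\circ\varphi_a)'(z)|\to\infty$ for almost every $(z,a)$.
\end{lem}

\begin{proof}
By (iii), the pair $(\varphi_a(z),\tau)$ is Oseledets regular for almost every $(z,a)$. By (ii) and the Cauchy estimates, $Dg_\tau^n$ contracts the vector $\varphi_a'(z)$ exponentially. This vector therefore lies in the sum of the Oseledets subspaces on which $f$ has a positive exponent.
\end{proof}

\subsection{Tail sets along unstable disks}

A tail set need not be saturated by unstable disks, but its far images almost are.

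\begin{lem}\label{hopf}
Let $A$ be a tail set. There are a regular itinerary $\tau$ and a sequence $n_k\to\infty$ with the following property. For every box $\varphi:\D\times E\to X$ with itinerary $\tau$, there are Borel sets $E_k\subset E$ such that
$$
\int_{\D\times E}\bigl|\1_{A_{n_k}}(\varphi(z,a))-\1_{E_k}(a)\bigr|\,d\Leb\longrightarrow0 .
$$
\end{lem}

\begin{proof}
Choose continuous functions $u_k$ with $\norm{u_k-\1_A}_{L^1(\nu)}\le2^{-k}$. Choose $n_k\ge k$ so that $u_k$ oscillates by at most $1/k$ on sets of diameter $e^{-\sqrt{n_k}}$. Almost everywhere we have $\1_{A_n}=\1_A\circ g_\tau^n$. Since $\sigma$ preserves $\hat\nu$,
$$
\int\bigl|\1_{A_{n_k}}(y)-u_k(g_\tau^{n_k}y)\bigr|\,d\hat\nu(y,\tau)\le2^{-k}.
$$
Summing over $k$, we see that $\1_{A_{n_k}}-u_k\circ g_\tau^{n_k}\to0$ in $L^1(\nu)$ for almost every $\tau$. Fix a regular $\tau$ with this property.

Let $\varphi$ be a box with itinerary $\tau$, and put $v_k(a)=u_k(g_\tau^{n_k}\varphi(0,a))$. By (ii), for large $k$ the function $u_k\circ g_\tau^{n_k}\circ\varphi_a$ is within $1/k$ of $v_k(a)$. By (iii), it follows that $\1_{A_{n_k}}\circ\varphi-v_k\to0$ in $L^1(\D\times E)$. Take $E_k=\{v_k>1/2\}$. For $b\in\{0,1\}$ we have $|b-\1_{E_k}|\le2|b-v_k|$, and the lemma follows.
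\end{proof}

\section{Intersecting the images of two boxes}\label{sec:wedge}

Throughout this section we assume that $\lambda_1^2>\lambda_2$, and we fix $\rho$ with $\sqrt{\lambda_2}<\rho<\lambda_1$. Note that $\rho>1$. Constants may depend on $f$ and on the boxes. Unless indicated, they do not depend on $n$ or on the set $F$ introduced below.

\subsection{The currents attached to a box}

Fix a smooth, compactly supported function $\xi:\D\to[0,1]$ that is not identically zero. Let $\varphi:\D\times E\to X$ be a box, and put $\Phi_{n,a}=f^n\circ\varphi_a$. For all but finitely many $a$, the disk $\varphi_a(\D)$ avoids $I_n$, so that $\Phi_{n,a}$ is holomorphic. For a Borel set $F\subset E$, define a positive $(1,1)$ current $S_n=S_n(F)$ by
$$
\pair{S_n}{\beta}=\int_F\Bigl(\int_\D\xi^2\,\Phi_{n,a}^*\beta\Bigr)da .
$$
Its mass $m_n=m_n(F)=\pair{S_n}{\omega}$ is at most a constant times $\int (f^n)^*\omega\wedge\omega$, and so is finite.

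The invariance of $\nu$ and property (iii) of a box give the inequality on which this section rests. For every Borel function $w\ge0$ and every $n$,
\begin{equation}\label{basic}
\int_{\D\times E}w\circ f^n\circ\varphi\;d\Leb\le C\int_X w\,d\nu .
\end{equation}

\begin{lem}\label{closed}
For every smooth function $v$ and every smooth $1$-form $\gamma$ on $X$,
$$
|\pair{S_n}{dd^cv}|\le C\norm{v}_{L^1},\qquad|\pair{S_n}{d\gamma}|\le C\sqrt{m_n}\,\norm{\gamma}_{L^2}.
$$
\end{lem}

\begin{proof}
By Stokes' formula on each disk, the first pairing equals $\int_F\int_\D(v\circ\Phi_{n,a})\,dd^c(\xi^2)\,da$. So its bound follows from \eqref{basic}. The second pairing equals $-\int_F\int_\D2\xi\,d\xi\wedge\Phi_{n,a}^*\gamma\,da$. Its modulus is at most
$$
C\int_{\D\times F}\bigl(|\gamma|\circ\Phi_{n,a}\bigr)\,\xi\,|\Phi_{n,a}'|\,d\Leb .
$$
Apply the Cauchy--Schwarz inequality, and then \eqref{basic} with $w=|\gamma|^2$.
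\end{proof}

We say that $F$ is \emph{$n$-admissible} if $\varphi(\D\times\overline F)$ avoids $I_n$. Any $F$ can be made $n$-admissible by removing an arbitrarily small neighborhood of finitely many points. If $F$ is $n$-admissible, then $\Phi'_{n,a}$ is bounded on the support of $\xi$, uniformly in $a\in F$. By \eqref{basic}, $S_n(F)$ is then a form with bounded measurable coefficients. The bound depends on $n$ and $F$, but it also holds for all subsets of $F$.

\subsection{Cohomology classes}

Although $S_n$ is not closed, we can give it a class $s_n=s_n(F)\in H^{1,1}_\R(X)$ by requiring that $s_n\cdot[\beta]=\pair{S_n}{\beta}$ for every harmonic $(1,1)$ form $\beta$. In particular $m_n=s_n\cdot[\omega]$.

\begin{prop}\label{class}
There is a function $c\in L^1(E)$ such that, with $c(F)=\int_Fc(a)\,da$,
$$
s_n(F)=c(F)\,\lambda_1^n\,\alpha^-+O(\rho^n).
$$
If $(\alpha^+)^2>0$, or if $\lambda_2=1$, then $c>0$ almost everywhere.
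\end{prop}

\begin{proof}
Let $\beta$ be a harmonic $(1,1)$ form. Write $f^*\beta=\beta'+dd^cv_\beta$, where $\beta'$ is the harmonic form in the class $f^*[\beta]$, and $v_\beta\in L^1(\nu)$ is smooth off $I$. Pulling back by $\Phi_{n,a}$ and integrating by parts gives
$$
\pair{S_{n+1}}{\beta}=\pair{S_n}{\beta'}+\int_F\int_\D(v_\beta\circ\Phi_{n,a})\,dd^c(\xi^2)\,da .
$$
Let $\beta$ run through a basis and use \eqref{basic}. We obtain
\begin{equation}\label{rec}
s_{n+1}(F)=f_*s_n(F)+\int_Fe_n(a)\,da,\qquad\int_E\norm{e_n(a)}\,da\le C,
\end{equation}
for some functions $e_n:E\to H^{1,1}_\R(X)$ that do not depend on $F$. Similarly, $s_0(F)=\int_Fs_0(a)\,da$ for a bounded function $s_0(a)$. Put
$$
c(a)=s_0(a)\cdot\alpha^++\sum_{j\ge0}\lambda_1^{-j-1}\,e_j(a)\cdot\alpha^+ .
$$
Then $c\in L^1(E)$, and \eqref{rec} gives
\begin{equation}\label{plus}
s_n(F)\cdot\alpha^+=c(F)\lambda_1^n+O(1).
\end{equation}
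The decomposition $H^{1,1}_\R(X)=\R\alpha^-\oplus(\alpha^+)^\perp$ is invariant under $f_*$. On the second summand, $f_*$ has spectral radius at most $\sqrt{\lambda_2}$. By \eqref{rec}, the component of $s_n$ in this summand is $O(\rho^n)$. This proves the first assertion.

For the second, let $\alpha=\alpha^++\alpha^-$ if $\lambda_2=1$, and $\alpha=\alpha^+$ otherwise. In the first case $f^*\alpha^-=\lambda_1^{-1}\alpha^-$, so \eqref{rec} shows that $s_n\cdot\alpha^-$ is bounded. Thus in both cases \eqref{plus} holds with $\alpha$ in place of $\alpha^+$.

The class $\alpha$ is nef and $\alpha^2>0$, so it contains a K\"ahler current \cite{DP}. That is, if $\beta$ is its harmonic representative, there are $\varepsilon>0$ and a quasi-plurisubharmonic function $v$ with $\beta+dd^cv\ge\varepsilon\omega$. By \eqref{basic}, $v\circ\Phi_{n,a}$ is integrable for almost every $a$. Pull the inequality back by $\Phi_{n,a}$, multiply by $\xi^2$, and integrate. Using \eqref{basic} once more, we get
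$$
\varepsilon\,m_n(F)\le s_n(F)\cdot\alpha+C\norm{v}_{L^1}\le c(F)\lambda_1^n+C'.
$$
If $|F|>0$, then $m_n(F)\to\infty$ by Lemma \ref{expand} and Fatou's lemma. Hence $c(F)>0$ for every such $F$.
\end{proof}

\subsection{The wedge product}

Let $S=S_n(F)$ and $S'=S'_n(F')$ come from two boxes, with $n$-admissible $F$ and $F'$. The second box may belong to another self-map of $X$. Write $s,s'$ for the classes of these currents and $m,m'$ for their masses. Both are forms with bounded coefficients, so $S\wedge S'$ is defined pointwise.

\begin{prop}\label{wedge}
We have
$$
\Bigl|\int_XS\wedge S'-s\cdot s'\Bigr|\le C(m+m'),
$$
with $C$ independent of $n$, $F$ and $F'$.
\end{prop}

\begin{proof}
Let $\theta$ be the harmonic part of $S$, which represents $s$. Let $G$ be the Green operator of the Laplacian $\Delta_\partial=\Delta_{\dbar}$. We have
$$
S=\theta+\partial\partial^*GS+\partial^*G\partial S=\theta+\dbar\,\dbar^*GS+\dbar^*G\dbar S .
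$$
Substitute the second expression into the term $\partial\partial^*GS$ of the first, and use $\partial^*\dbar=-\dbar\partial^*$. This gives
$$
S=\theta+\partial\dbar v+b,\qquad v=-\partial^*\dbar^*G^2S,\qquad b=\partial^*G\partial S+\partial\partial^*G\dbar^*G\dbar S .
$$
The function $v$ is the image of $S$ under a pseudodifferential operator of order $-2$. Such an operator is bounded on $L^1$, and $S$ is positive. So $\norm{v}_{L^1}\le Cm$, and also $v\in W^{2,2}$. The form $b$ has no harmonic part, and it is the image of $dS$ under an operator of order $-1$. By Lemma \ref{closed}, $\norm{dS}_{L^2}\le C\sqrt m$. So $\norm{b}_{L^2}\le C\sqrt m$.

Decompose $S'=\theta'+\partial\dbar v'+b'$ in the same way. We have $\int b\wedge\theta'=0$. We also have $\int b\wedge\partial\dbar v'=\int S\wedge\partial\dbar v'$, because $S-b$ is closed. Therefore
$$
\int S\wedge S'=s\cdot s'+\int\partial\dbar v\wedge S'+\int S\wedge\partial\dbar v'+\int b\wedge b' .
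$$
The first estimate of Lemma \ref{closed} extends by approximation to functions in $W^{2,2}$. It bounds the second and third terms on the right by $Cm$ and $Cm'$. The last term is at most $C\sqrt{mm'}$ in modulus.
\end{proof}

Since $m_n=O(\lambda_1^n)$, Propositions \ref{class} and \ref{wedge} give the formula we need. For two boxes of $f$, and for all $n$-admissible $F$ and $F'$,
\begin{equation}\label{key}
\int_XS_n(F)\wedge S_n'(F')=c(F)\,c'(F')\,(\alpha^-)^2\,\lambda_1^{2n}+O(\lambda_1^n\rho^n).
\end{equation}

\section{Ergodicity}\label{sec:ergodic}

\subsection{Non-invertible maps}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\lambda_2>\lambda_1$. Then $\nu$ is the equilibrium measure of $f$, and $\lambda_2^{-n}f^n_*u\to\int u\,d\nu$ in $L^2(\nu)$ for every smooth $u$ by \cite{DS}. This implies exactness. So we may assume that $2\le\lambda_2\le\lambda_1$, and in particular that $\lambda_1^2>\lambda_2$. By Proposition \ref{isotropic}, we may also assume that $(\alpha^+)^2>0$ and $(\alpha^-)^2>0$.

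Suppose that $A$ is a tail set with $0<\nu(A)<1$. Let $\tau$ and $(n_k)$ be given by Lemma \ref{hopf}, and put $\varepsilon=\frac12\min(\nu(A),1-\nu(A))$. Since $\nu(P)=1$, Lemma \ref{cover} provides finitely many boxes with itinerary $\tau$ whose images cover a set of measure at least $1-\varepsilon$. Both $A_{n_k}$ and its complement meet this set in measure at least $\varepsilon$.

Pass to a subsequence. One fixed box $\varphi:\D\times E\to X$ then meets every $A_{n_k}$ in a set whose measure is bounded below. Another fixed box $\varphi':\D\times E'\to X$, possibly the same one, does so for the complements. Let $E_k\subset E$ and $E_k'\subset E'$ be the sets given by Lemma \ref{hopf}. By that lemma and property (iii), there is $\delta>0$ such that for all large $k$,
$$
|E_k|\ge2\delta\quad\text{and}\quad|E'\setminus E_k'|\ge2\delta .
$$

By Proposition \ref{class}, the functions $c$ and $c'$ of the two boxes are positive almost everywhere. So $c(F)$ and $c'(F')$ are bounded below by a positive constant whenever $|F|,|F'|\ge\delta$. By \eqref{key}, we can fix $n$ such that
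\begin{equation}\label{one}
\int_XS_n(F)\wedge S'_n(F')\ge1
\end{equation}
for all $n$-admissible $F$ and $F'$ of area at least $\delta$.

Choose sets $O$ and $O'$ of area less than $\delta$ such that $E\setminus O$ and $E'\setminus O'$ are $n$-admissible. Put
$$
F_k=E_k\setminus O,\qquad F_k'=E'\setminus(E_k'\cup O').
$$
Then \eqref{one} holds for $F_k$ and $F_k'$. As $n$ is fixed, the coefficients of $S_n(F_k)$ and $S'_n(F'_k)$ are bounded uniformly in $k$.

Since $f^{-n}(A_{n_k+n})=A_{n_k}$, the mass of $S_n(F_k)$ outside $A_{n_k+n}$ is at most
$$
C_n\,\Leb\{(z,a)\in\D\times F_k:\varphi(z,a)\notin A_{n_k}\}.
$$
This tends to $0$ as $k\to\infty$, by Lemma \ref{hopf}. In the same way, the mass of $S_n'(F_k')$ on $A_{n_k+n}$ tends to $0$. Split the integral in \eqref{one} between $A_{n_k+n}$ and its complement. On each part, one factor is uniformly bounded and the other tends to $0$ in $L^1$. So the integral tends to $0$, which is a contradiction.
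\end{proof}

\begin{proof}[Proof of Corollary \ref{other}]
Let $\tilde Y$ be a desingularization of an irreducible component of the cyclic cover of $Y$ defined by $\eta^{1/m}$. The tautological meromorphic $2$-form on $\tilde Y$ is square integrable, hence holomorphic. Since $g^*\eta$ is a constant multiple of $\eta$, the map $g$ lifts to the cyclic cover. After composing with a deck transformation, the lift preserves the chosen component. It has the same dynamical degrees as $g$.

By \cite[Theorem 4]{DDG1}, a compact K\"ahler surface carrying a map of small topological degree is rational or has Kodaira dimension zero. Since $\tilde Y$ has a nonzero holomorphic $2$-form, it is bimeromorphic to a K3 surface or a torus. The lift is exact by Theorem \ref{main} or Lemma \ref{torus}, and so is its factor $g$.

If $Y$ is not rational, it has Kodaira dimension zero by the same theorem. Then $H^0(Y,K_Y^{\otimes m})$ is one-dimensional for some $m$, and a suitably scaled generator serves as $\eta$.
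\end{proof}

\subsection{Automorphisms}

\begin{proof}[Proof of Theorem \ref{auto}]
Let $A\subset P$ be invariant, and suppose that $0<\nu(A)<\nu(P)$. Then $A$ is a tail set with $A_n=A$, and there is only one itinerary. Lemma \ref{hopf} shows that, for every box $\varphi$, the function $\1_A\circ\varphi$ agrees almost everywhere with a function of $a$ alone. By Lemma \ref{cover}, there are therefore a box of $f$ and a set $F$ with $|F|>0$ such that every $S_n(F)$ vanishes almost everywhere outside $A$.

Since $\chi^-=-\chi^+$, the set $P$ is the same for $f^{-1}$. Apply the same argument to $f^{-1}$ and $P\setminus A$. We get a box of $f^{-1}$ and a set $F'$ with $|F'|>0$ such that the corresponding forms $S_n'(F')$ vanish almost everywhere on $A$. Hence $S_n(F)\wedge S_n'(F')=0$ for all $n$.

There are no indeterminacy points, so $F$ and $F'$ are $n$-admissible for every $n$. Passing from $f$ to $f^{-1}$ exchanges $\alpha^+$ and $\alpha^-$. Propositions \ref{class} and \ref{wedge} therefore give
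$$
\int_XS_n(F)\wedge S'_n(F')=c(F)\,c'(F')\,\lambda_1^{2n}+O(\lambda_1^n\rho^n),
$$
with $c(F)c'(F')>0$. This is a contradiction, so $\nu|_P$ is ergodic.

The same holds for every iterate of $f$. By Pesin's theorem \cite{Pe}, an ergodic component of the volume with nonzero exponents is the union of finitely many sets, cyclically permuted, on which an iterate is Bernoulli. Here there can be only one such set.
\end{proof}

\section{Hyperbolic examples}\label{sec:examples}

\subsection{Construction}

Let $\mathcal E$ be an elliptic curve with $2$-torsion points $a_1,\dots,a_4$, and let $X$ be the Kummer surface of $\mathcal E\times\mathcal E$. It contains sixteen exceptional curves $N_{ij}$, lying over the points $(a_i,a_j)$. It also contains the images $C_i$ of $\{a_i\}\times\mathcal E$ and $D_j$ of $\mathcal E\times\{a_j\}$. All of these are $(-2)$-curves, and the only intersections between them are $C_i\cdot N_{ij}=D_j\cdot N_{ij}=1$. The cycle
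$$
\Gamma=C_1+N_{11}+D_1+N_{21}+C_2+N_{22}+D_2+N_{12}
$$
is nef with $\Gamma^2=0$, so it is a fiber of a genus one fibration. The eight curves $N_{ij}$ with exactly one index in $\{1,2\}$ are sections, and the other eight lie in fibers. Take $N_{13}$ as zero section, and let $h:X\dashrightarrow X$ be multiplication by $3$ along the fibers. It has topological degree $9$.

Let $\psi$ be the automorphism of $X$ induced by $M=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $e^u$ and $e^s$ be the orthogonal eigenlines of $M$, with eigenvalues $\mu>1$ and $\mu^{-1}$. Off the curves $N_{ij}$, tangent vectors of $X$ are identified with vectors of $\C^2$ up to sign. So $e^u$ and $e^s$ define line fields there, and we measure vectors with the flat metric. Put
$$
f_p=h\circ\psi^p .
$$
We will show that $f_p$ satisfies Theorem \ref{examples} for all large $p$.

\begin{lem}\label{transverse}
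For almost every $x$, the nine lines $Dh_y(e^u)$, $y\in h^{-1}(x)$, are not all equal. For almost every $y$, we have $Dh_y(e^u)\ne e^s$.
\end{lem}

\begin{proof}
Each of the two coincidences either holds identically or is confined to a proper analytic set. If the second holds identically, so does the first. So it suffices to rule out that the nine lines always agree.

A computation in blow-up coordinates shows that the line field $e^u$ extends across $N_{ij}$, except at one point, and is tangent to $N_{ij}$ there. Let $\Gamma'$ be a general fiber, and let $\Theta\subset\Gamma'$ be the set of points where $\Gamma'$ is tangent to $e^u$. The preimage of $\Gamma'$ in $\mathcal E\times\mathcal E$ is a double cover branched at eight points, so it has genus $5$. Let $\ell$ be a nonzero constant $1$-form vanishing on $e^u$. Its restriction to this curve has eight zeros, counted with multiplicity. None is a $2$-torsion point, since the tangent direction at such a point is given by $\Gamma'\cap N_{ij}$, which is a general point of the section $N_{ij}$. Thus $\Theta$ has between one and four points.

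Near $\Gamma'$, the map $h$ is unramified and preserves the fibers. If the nine lines always agreed, $\Theta$ would be invariant under translation by the nine points of order dividing $3$. This is impossible.
\end{proof}

\subsection{Degrees and eigenclasses}

\begin{lem}\label{nonkummer}
For large $p$, the map $f_p$ has small topological degree and is not a Kummer example.
\end{lem}

\begin{proof}
The form $i\ell\wedge\bar\ell$ induces a positive closed current $T$ on $X$ with $\psi_*T=\mu^2T$. So its class is a multiple of the eigenclass $\alpha^-_\psi$ of $\psi$. By Lemma \ref{transverse}, the absolutely continuous part of $h_*T$ is positive definite almost everywhere. Boucksom's formula for the volume of a class \cite{Bo} then shows that the nef class $h_*\alpha_\psi^-$ has positive square. In particular $h_*\alpha^-_\psi\cdot\alpha^+_\psi>0$.

As $p\to\infty$, the operators $\mu^{-2p}(f_p)_*$ converge to $\beta\mapsto(\beta\cdot\alpha_\psi^+)\,h_*\alpha^-_\psi$. This limit has rank one and a positive eigenvalue. Hence $\lambda_1(f_p)\to\infty$, while $\lambda_2(f_p)=9$. Moreover the line spanned by the eigenclass $\alpha^-$ of $f_p$ converges to $\R\,h_*\alpha_\psi^-$. So $(\alpha^-)^2>0$ for large $p$.

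For a Kummer example with $\lambda_2<\lambda_1$, the class $\alpha^-$ is induced by the constant semipositive form of rank one that vanishes on the expanding direction of the torus. Its square is therefore zero.
\end{proof}

\subsection{The negative exponent}

\begin{proof}[Proof of Theorem \ref{examples}]
For large $p$, Lemma \ref{nonkummer} and Theorem \ref{main} show that $\nu$ is exact for $f_p$. In particular the exponents $\chi^\pm$ are constant. It remains to prove that $\chi^-<0$. The flat metric differs from $\omega$ by a distortion whose logarithm is $\nu$-integrable. So it gives the same exponents, and $\log\norm{Dh}$ is integrable for it.

Write $w=w_u+w_s$ for the decomposition of a vector along $e^u$ and $e^s$. Consider the cones of nonzero vectors
$$
K^u=\{|w_s|\le\varepsilon|w|\},\qquad K^s=\{|w_u|\le\varepsilon|w|\},
$$
and the sets
$$
Y_1=\{y:Dh_y(K^u)\cap K^s\ne\emptyset\},\qquad Y_2=\Bigl\{x:\bigcap_{h(y)=x}Dh_y(K^u)\ne\emptyset\Bigr\}.
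$$
By Lemma \ref{transverse}, we can fix $0<\varepsilon<1$ so that $\nu(Y_1)+\nu(Y_2)\le1/36$. Take $p$ with $\mu^{p}\ge1/\varepsilon$. If $w\notin K^u$, then $M^{-p}w\in K^s$ and $|M^{-p}w|\ge\varepsilon\mu^p|w|$. For every $w$ we have $|M^{-p}w|\ge\mu^{-p}|w|$.

Choose $y_0$ at random with law $\nu$, and let $w_0$ be a unit vector in $e^s$ at $y_0$. Given $(y_n,w_n)$, put $x_{n+1}=\psi^{-p}(y_n)$. Choose $y_{n+1}$ uniformly in $h^{-1}(x_{n+1})$, and put
$$
w_{n+1}=(Dh_{y_{n+1}})^{-1}M^{-p}w_n .
$$
Then $(x_n)$ is a random backward orbit of $f_p$, and each $x_n$ and each $y_n$ has law $\nu$.

Let $b_n$ be the probability that $w_n\in K^u$. If $w_n\notin K^u$ and $w_{n+1}\in K^u$, then $y_{n+1}\in Y_1$. If $x_{n+1}\notin Y_2$, then at least one of the nine choices of $y_{n+1}$ gives $w_{n+1}\notin K^u$, whatever $w_n$ is. Therefore
$$
b_{n+1}\le\tfrac1{36}+\tfrac89\,b_n .
$$
Since $b_0=0$, we get $b_n\le1/4$ for all $n$. So the expected value of $\log(|w_{n+1}|/|w_n|)$ is at least
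$$
(1-2b_n)\,p\log\mu+\log\varepsilon-\int\log\norm{Dh}\,d\nu\ \ge\ \frac p2\log\mu+\log\varepsilon-\int\log\norm{Dh}\,d\nu .
$$
The right side is a lower bound for the top exponent $-\chi^-$ of the inverse branches of $f_p$. It is positive when $p$ is large.
\end{proof}

\end{document}
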